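# Absence of embedded eigenvalues and inviscid damping for Kelvin–Stuart cat's-eye flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove linear inviscid damping for the whole family of Kelvin–Stuart vortices under co-periodic perturbations, with no smallness or spectral assumption. The main step is to show that the linearized Euler operator has no nonzero eigenvalue, either embedded in the continuous spectrum or at a threshold. We show that an eigenfunction would be analytic across the separatrix, continue it into the complex domain, and conclude by Liouville's theorem. It follows that every linearized solution relaxes to a steady or uniformly drifting state. The velocity of the remainder tends to zero and is square integrable in space-time, and its vorticity scatters to a solution of the passive transport equation.

## 1. Introduction

### 1.1. Motivation and background

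Let $\Omega=\mathbb T_{2\pi}\times\mathbb R$, $0<\epsilon<1$ and
$$K=\cosh y+\epsilon\cos x .$$
The Kelvin–Stuart vortex [17] is the steady Euler flow with stream function $\psi_\epsilon=\ln (K/\sqrt{1-\epsilon^2})$ and vorticity $\omega_\epsilon=-(1-\epsilon^2)K^{-2}$. It is the classical model of a rolled-up mixing layer. It has a saddle at $(0,0)$ and a centre at $(\pi,0)$. The separatrix $K=1+\epsilon$ divides the trapped streamlines from the untrapped ones.

The linearized vorticity equation is
$$\partial_t\omega=\mathcal L\omega:=-X(\omega-V\psi),\qquad -\Delta\psi=\omega,\tag{1.1}$$
where
$$X=K^{-1}(\sinh y\,\partial_x+\epsilon\sin x\,\partial_y),\qquad V=2(1-\epsilon^2)K^{-2}.$$
We take $\nabla\psi\in L^2(\Omega)$ and work in the energy space of [13],
$$\mathcal X=\Big\{\omega:\ \|\omega\|_{\mathcal X}^2=\iint_\Omega \frac{|\omega|^2}{V}\,dxdy<\infty,\quad \iint_\Omega\omega\,dxdy=0\Big\}.$$

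After the partial result of Holm, Marsden and Ratiu [8], Liao, Lin and Zhu [13] proved that all these vortices are spectrally and orbitally stable for co-periodic perturbations, and linearly unstable for every longer period. Their theory keeps a co-periodic perturbation small. It does not decide whether the perturbed cat's eye settles down or oscillates forever.

Relaxation by mixing, or inviscid damping, is well understood near shear flows and radial vortices, where the linear problem reduces to ordinary differential equations [1, 2, 10, 20]. Ren and Zhang [16] treated the shear member $\epsilon=0$ of the present family. For other flows, the RAGE theorem gives time-averaged damping on the continuous spectral subspace (Lin and Xu [14]), but it does not identify that subspace. The closest result to ours is due to Dahne and Jia [4]. They exclude nonzero embedded eigenvalues and obtain sharp decay rates for the flow with stream function $\cos x+\cos y$ on the square torus. For the Vlasov–Poisson system, Hadžić and Moreno [7] exclude embedded eigenvalues for a class of BGK waves. We know of no such result for any Kelvin–Stuart vortex with $\epsilon>0$.

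The obstruction is the separatrix. The particle period is unbounded there, so every nonzero frequency resonates with infinitely many streamlines, and the Biot–Savart law couples all of them.

### 1.2. Main results

The first theorem rules out undamped oscillations.

**Theorem 1.1.** *Let $0<\epsilon<1$. Then $\mathcal L$ has no nonzero eigenvalue on $\mathcal X$.*

The second describes the long-time behavior of all solutions.

**Theorem 1.2.** *Let $0<\epsilon<1$. Every solution of (1.1) with $\omega(0)\in\mathcal X$ has the form*
$$\omega(t)=\omega_\infty+a(t)\,\partial_x\omega_\epsilon+\omega_d(t),$$
*where $\omega_\infty\in\mathcal X$ satisfies $\mathcal L\omega_\infty=c_\infty\partial_x\omega_\epsilon$ for a constant $c_\infty$, and $a\in C^1$. If $\vec u_d$ is the velocity of $\omega_d$, then*
$$\int_0^\infty\Big(\|\vec u_d(t)\|_{L^2(\Omega)}^2+|\dot a(t)-c_\infty|^2\Big)dt\le C_\epsilon\|\omega(0)\|^2_{\mathcal X}.\tag{1.2}$$
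*Moreover, there is $\omega_+\in\mathcal X$ such that, as $t\to\infty$,*
$$\|\vec u_d(t)\|_{L^2(\Omega)}+|\dot a(t)-c_\infty|+\|\omega_d(t)-e^{-tX}\omega_+\|_{\mathcal X}\to0 .\tag{1.3}$$

The flow (1.1) induces a group on $\mathcal X/\mathrm{span}\{\partial_x\omega_\epsilon,\partial_y\omega_\epsilon,\partial_\epsilon\omega_\epsilon\}$ that is unitary for the conserved energy.

**Corollary 1.3.** *The generator of this group has purely absolutely continuous spectrum on the orthogonal complement of its kernel.*

By unitarity and time translation, no uniform pointwise decay rate can hold for data in $\mathcal X$. We do not address rates for smoother data, or nonlinear asymptotic stability.

### 1.3. Main ideas in the proof

**Analyticity at the separatrix.** We extend an eigenfunction to complex values of one coordinate by solving a wave equation, following Lewy [12] and Garabedian [6]. We do this in two conformal charts, adapted to the untrapped and to the trapped streamlines. The two extensions disagree by a single function $m$ of the complexified streamline label. This function vanishes at the resonances, which accumulate at the separatrix. It also satisfies a $\bar\partial$-inequality, and these two facts force $m=0$.

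**Thresholds.** If the frequency is a multiple of the rotation frequency at an elliptic point, the local equation has a singular solution of finite energy. We show that its continuation would be unbounded on a family of closed orbits in imaginary time, where the eigenvalue equation gives a uniform bound.

**Global continuation.** The complex level curves of $K$ have genus one, so their periods cannot all be real. A cycle with non-real period is never resonant, and the eigenfunction continues across it. In this way the eigenfunction becomes meromorphic and periodic in $y$, and Liouville's theorem applies.

**Damping.** We prove a uniform resolvent estimate by compactness, as Wei, Zhang and Zhao [20] did for shear flows. At an elliptic point the relevant exponent is $\sqrt{k^2+c}$, where $c=8$ for radial vortices [1, 10]. For the Kelvin–Stuart family $c<8$, which is what both the threshold argument and the resolvent estimate need.

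Section 2 collects the tools. Sections 3 and 4 prove analyticity, Section 5 proves Theorem 1.1, and Section 6 proves Theorem 1.2.

## 2. Streamline geometry and continuation principles

### 2.1. The sphere and the energy

By [13, Section 2.4], the metric $\frac12V(dx^2+dy^2)$ makes $\Omega\cup\{y=\pm\infty\}$ a unit sphere $S$. We call the two added points the *poles*. Near $y=+\infty$ we use
$$z=e^{-y+ix},\qquad w=e^{-y-ix},\qquad K=\frac{1+zw+\epsilon(z+w)}{2\sqrt{zw}} .\tag{2.1}$$
The field $X$ is analytic on $S$ and skew-adjoint for $\langle f,g\rangle=\iint f\bar gV\,dxdy$.

The operator $N=-V^{-1}\Delta$ has eigenvalues $n(n+1)/2$, and
$$\ker(N-1)=\mathcal H_1:=\mathrm{span}\{\partial_x\psi_\epsilon,\partial_y\psi_\epsilon,\partial_\epsilon\psi_\epsilon\}.$$
For $f=\omega/V$, which has mean zero on $S$, equation (1.1) reads
$$\partial_tf+XAf=0,\qquad A=1-N^{-1}\ge0,\qquad \ker A=\mathcal H_1.\tag{2.2}$$
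The energy $\langle Af,f\rangle$ is conserved. Hence all eigenvalues are purely imaginary.

### 2.2. Periods and elliptic points

The untrapped and trapped streamlines $K=\kappa$ have periods
$$T_{\rm out}=\int_0^{2\pi}\frac{\kappa\,dx}{\sqrt{(\kappa-\epsilon\cos x)^2-1}}=\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{\kappa^2\,dx\,ds}{\kappa^2-(\cos s+\epsilon\cos x)^2},\tag{2.3}$$
$$T_{\rm in}=\int_0^{2\pi}\frac{\kappa\,d\vartheta}{\sqrt{(1+E\sin^2\vartheta)(\epsilon-E\cos^2\vartheta)}},\qquad E=\frac{\kappa-1+\epsilon}2.\tag{2.4}$$
The second formula uses the parametrization
$$\sinh\tfrac y2=\sqrt E\sin\vartheta,\qquad \sqrt\epsilon\cos\tfrac x2=\sqrt E\cos\vartheta.\tag{2.5}$$
Differentiating the integrands gives $T_{\rm out}'<0<T_{\rm in}'$. Thus there are three families of closed streamlines, surrounding the three *elliptic points*: the centre and the two poles. On each family the period $T$ increases from a value $T_0>0$ to $\infty$.

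**Lemma 2.1.** *Near each elliptic point there are analytic coordinates, with polar form $(r,\theta)$, in which*
$$X=\frac{2\pi}T\partial_\theta,\qquad T=T_0(1+r^2),\qquad N=-W^{-1}L,\qquad L=\partial_ia^{ij}\partial_j,\qquad\det(a^{ij})=1.$$
*Here $W=W(r^2)$, and $c:=W(0)$ satisfies $0<c<8$. The reflection in $y=0$ (at the centre) or in $x=0$ (at a pole) acts by $\theta\mapsto-\theta$.*

*Proof.* By (2.3)–(2.4), the field $TX/2\pi$ generates an analytic circle action. Linearize this action together with the reflection by averaging, and then reparametrize $r$. Conformal invariance of the Dirichlet integral gives $\det(a^{ij})=1$.

If $\mu$ is the $V$-area enclosed by a streamline, then $\pi c=\lim\mu/(T/T_0-1)$. At a pole,
$$\mu\sim\frac{2\pi(1-\epsilon^2)}{\kappa^2},\qquad \frac T{T_0}-1\sim\frac{1+\epsilon^2}{2\kappa^2},\qquad c=\frac{4(1-\epsilon^2)}{1+\epsilon^2}.$$
At the centre,
$$\mu\sim\frac{8\pi(1+\epsilon)E}{(1-\epsilon)\sqrt\epsilon},\qquad \frac T{T_0}-1\sim\frac{(1+6\epsilon+\epsilon^2)E}{4\epsilon(1-\epsilon)},\qquad c=8-\frac{8(1-\sqrt\epsilon)^4}{1+6\epsilon+\epsilon^2}.\qquad\square$$

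### 2.3. The eigenvalue system

Suppose $\mathcal L\omega=i\lambda\omega$ with $\lambda\in\mathbb R\setminus\{0\}$, and put $\zeta=(\psi-\omega/V)/(i\lambda)$. Then $\omega=VX\zeta$ and
$$-\Delta\psi=V(\psi-i\lambda\zeta),\qquad (X+i\lambda)\zeta=\psi.\tag{2.6}$$
Let $S^*$ be the sphere without its elliptic points. Theorem 1.1 follows from the next statement, whose weaker hypothesis is needed in Section 6.

**Theorem 2.2.** *Let $\lambda\in\mathbb R\setminus\{0\}$. If $\psi\in H^1(S)$ and $\zeta\in L^2_{\rm loc}(S^*)$ solve (2.6) on $S^*$, then $\psi$ and $\zeta$ are constant.*

Such a solution is fixed throughout Sections 3–5.

### 2.4. Two continuation lemmas

Eliminating $\zeta$ gives
$$(X+i\lambda)\Delta\psi+VX\psi=0.\tag{2.7}$$
In the complex region $K\ne0$, the characteristics of (2.7) are the *null lines* $x\pm iy=\mathrm{const}$ and the *leaves* $K=\mathrm{const}$.

On the real planes $\{(x,is)\}$ and $\{(is,y)\}$, the Laplacian is a wave operator and $X$ is $i$ times a real field. There the null lines become light rays and the leaves become real curves. A *time function* is a function with positive derivative along both light rays in the direction of increasing $|s|$.

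We use two classical results for linear equations with analytic coefficients (see also [9, Section 9.4]).

* **Zerner [21].** A holomorphic solution defined on one side of a $C^1$ real hypersurface extends across each point where the complex tangent is noncharacteristic.
* **Bony–Schapira [3].** A real analytic solution defined on one side of a $C^1$ hypersurface extends across a point if, near that point, the principal part is hyperbolic in the direction of the normal.

The characteristic case of the next lemma is a version of a result of Tsuno [19].

**Lemma 2.3.** *Let $\rho$ be smooth and real near a point $p$, with $\rho(p)=0$, $K(p)\neq0$ and $dK(p)\ne0$. Assume that $d\rho(p)$ does not vanish on either null line. Assume also that the restriction of $\rho$ to the leaf through $p$ has either nonzero differential at $p$, or a Hessian with a negative direction. Then a holomorphic solution of (2.7) in $\{\rho<0\}$ extends near $p$.*

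*The same holds for analytic solutions on the two real planes above, if $\rho$ is a time function.*

*Proof.* Only the Hessian case is not covered by the quoted theorems. Choose coordinates $(t,h)$, with $t=t_1+it_2$ and leaves $h=\mathrm{const}$, such that
$$\rho\le\operatorname{Re}h-at_1^2+M(t_2^2+|h|^2),\qquad a>0.$$
For small $\delta>0$ let $\rho'=\operatorname{Re}h+(M+1)(t_2^2+|h|^2)-\delta t_1$. Its level sets are noncharacteristic near $p$, since $\partial_{t_1}\rho'\ne0$. On $\{\rho\ge0,\ \rho'\le0\}$ we have $at_1^2+t_2^2+|h|^2\le\delta t_1$, so this set is compact in the coordinate patch. Zerner's theorem therefore extends the solution to $\{\rho<0\}\cup\{\rho'<b\}$ as $b$ increases past $0$. In the real case, omit $t_2$ and $\operatorname{Im}h$ and use Bony–Schapira. $\square$

**Lemma 2.4.** *Let $\gamma$ be a closed piecewise smooth path in a leaf $K=\kappa_0\ne0$, along which $\nabla K\cdot\nabla K\neq0$. Assume that its period for $X$ is not real. Let $\psi$ be a holomorphic solution at all points near $\gamma$ where*
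$$\operatorname{Re}\big(e^{i\vartheta}(K-\kappa_0)\big)>C\operatorname{dist}(\cdot,\gamma)^2 .$$
*Then $\psi$ extends to a neighborhood of $\gamma$.*

*Proof.* The flow of $\nabla K/(\nabla K\cdot\nabla K)$ gives coordinates $(t,\kappa)$ along $\gamma$. In them, the Poisson equation expresses $\psi_{\kappa\kappa}$ linearly through $\psi_{tt},\psi_{t\kappa},\psi_t,\psi_\kappa,\psi,\zeta$. On each nearby leaf, with period $T(\kappa)$,
$$\zeta=\mathcal G_\kappa\psi:=\big(e^{i\lambda T(\kappa)}-1\big)^{-1}\oint e^{i\lambda t'}\psi\,dt',\tag{2.8}$$
where the loop starts at the point considered and $t'$ is the time along it.

Let $\mathcal O_d$ be the space of bounded holomorphic functions on the abstract annular $d$-neighborhood of the path. The operator $\mathcal G_\kappa$ is bounded on $\mathcal O_d$ uniformly in $d$, and is holomorphic in $\kappa$. The Cauchy data at $\kappa_1=\kappa_0+C'd^2e^{-i\vartheta}$ belong to $\mathcal O_d$. The linear abstract Cauchy–Kovalevskaya theorem [18, §17] gives a solution with values in $\mathcal O_{d/2}$ for $|\kappa-\kappa_1|<c'd$, with $c'$ independent of $d$ and of the data. For small $d$ this disc contains $\kappa_0$. The extension is single-valued because it agrees with $\psi$ on one side. $\square$

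We apply these lemmas by *sweeping*. Suppose that the sublevel sets of $\rho$ are compact outside an open set where $\psi$ is already defined, and that one of the lemmas applies at every remaining point. Then there is no first level at which continuation stops. The local extensions are compatible because they agree on the lower side of the level set.

## 3. Analyticity across the separatrix

**Proposition 3.1.** *The functions $\psi$ and $\zeta$ are real analytic on $S^*$.*

The map $(x,y)\mapsto(-x,-y)$ preserves (2.6). We may therefore assume in this section that it multiplies $\psi$ and $\zeta$ by some $\sigma\in\{\pm1\}$. Since $\psi\in H^2_{\rm loc}(S^*)$ is continuous, we may also assume $\psi(0,0)=0$, subtracting a constant solution if $\sigma=1$.

### 3.1. Two conformal charts

Label the streamlines by
$$h=\tfrac12(K-1-\epsilon)=\sinh^2\tfrac y2-\epsilon\sin^2\tfrac x2,\qquad h_1=h,\qquad h_2=-h.$$
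Fix an open interval $I\ni0$ with compact closure in $(-\epsilon,\infty)$.

Chart 1 is $(\alpha,\beta)=(x/2,y/2)$. Chart 2 is defined by
$$\frac{(\cos\alpha,\ \sinh\beta,\ \sin\alpha)}{\cosh\beta}=\frac{(\cos\frac x2,\ \sin\frac x2,\ \sinh\frac y2)}{\cosh\frac y2}.$$
Both sides are Mercator parametrizations, so chart 2 is conformal away from the elliptic points. Each chart maps $\{0<\alpha<\pi,\beta>0\}$ onto $\{0<x<2\pi,y>0\}$, and the line $\alpha=\pi/2$ onto $x=\pi$. In chart $j$, both $\psi$ and $\zeta$ satisfy
$$f(-\alpha,-\beta)=\sigma f(\alpha,\beta),\qquad f(\alpha+\pi,\beta)=\sigma_jf(\alpha,\beta),\qquad\sigma_1=1,\quad\sigma_2=\sigma.\tag{3.1}$$

A direct computation gives
$$Y^2=\sin^2\alpha+\tilde h_j,\qquad\tilde h_1=\frac{h_1}\epsilon,\qquad \tilde h_2=\frac{h_2}{1-h_2},\tag{3.2}$$
where, in charts 1 and 2 respectively,
$$Y=\frac{\sinh\beta}{\sqrt\epsilon},\qquad Y=\sinh\beta\left(\frac{\epsilon+(1-\epsilon)\sin^2\alpha}{1+(1-\epsilon)\sinh^2\beta}\right)^{1/2}.$$

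We keep $\alpha$ real and complexify $\beta=\beta_1+is$, with $s$ small. Chart $j$ is used only for $h$ near $\bar I$ with $\operatorname{Re}h_j$ above a small negative number. In this range $|\partial_\beta h|\asymp|Y|\asymp|\beta|$ and $|\operatorname{Im}Y|\asymp|s|$.

For $h_j\notin(-\infty,0]$, let $\gamma_j(h)$ be the path (3.2) with $0\le\alpha\le\pi$ and $\operatorname{Re}Y>0$. The time along it, normalized by $t=0$ at $\alpha=\pi/2$, satisfies $dt=\tau_j\,d\alpha/Y$. Here $\tau_j(\alpha,h)$ is analytic, even and $\pi$-periodic in $\alpha$, and positive for real $h$. The time runs from $-\theta_j$ to $\theta_j$, where $2\theta_1=T_{\rm out}$ and $4\theta_2=T_{\rm in}$.

Put $\vartheta_j=|\arg h_j|$. On $\gamma_j(h)$,
$$|s||Y|\le C|h|\vartheta_j,\qquad\int_0^\pi\frac{|s|}{|Y|^2}\,d\alpha\le C\vartheta_j.\tag{3.3}$$
Indeed, $|Y|^2\asymp\sin^2\alpha+|h|$ and $|s||Y|\le C|\operatorname{Im}h|$, except when $\vartheta_j>3\pi/4$ and $\sin^2\alpha\le C|h|$. In that case use $|s|\le C|Y|$. It follows from (3.3) that $\operatorname{Im}t$ is bounded.

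Let $j'=3-j$. When $h_j$ approaches a small negative number from above or below, $\gamma_j$ tends to the real path $\gamma_{j'}$ with two arcs in $\{\beta_1=0\}$ attached. Each arc has duration $\mp i\varpi(h)$, where $\varpi$ is analytic near $0$ and $\varpi(0)>0$. Consequently, near $h=0$,
$$\theta_j-\theta_{j'}=\mp i\varpi\quad(\pm\operatorname{Im}h_j>0),\qquad\theta_j=-\frac\varpi\pi\ln h_j+\text{an analytic function}.$$
Set $E_j=\sigma_je^{2i\lambda\theta_j}$. Since $\theta_j'\ne0$ for real $h_j>0$, we obtain
$$|E_j|\asymp1,\qquad|E_j-1|\ge C^{-1}\vartheta_j,\qquad|E_1-E_2|\ge C^{-1}\ \text{ near }h=0.\tag{3.4}$$
The positive zeros $h^{(l)}$ of $E_1-1$ tend to $0$, and the ratio of consecutive zeros has a limit in $(0,1)$.

### 3.2. The closing conditions

For a function $\tilde\psi_j$ on $\gamma_j(h)$, define
$$I_j^-=\int_{\alpha=0}^{\pi/2}e^{i\lambda t}\tilde\psi_j\,dt,\qquad I_j^+=\int_{\alpha=\pi/2}^{\pi}e^{i\lambda t}\tilde\psi_j\,dt,\qquad F_j=I_j^++E_jI_j^-.$$
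Let $G(h)$ be the value of $\zeta$ on $\{x=\pi,\ y>0\}$. With $\tilde\psi_j=\psi$, the transport equation and (3.1) give
$$(E_j-1)G=F_j\qquad\text{for a.e. real }h_j>0.\tag{3.5}$$

**Lemma 3.2.** *The function $\zeta$ is locally bounded on $S^*$.*

*Proof.* Suppose $\psi\in C^\mu$ locally, with $0<\mu\le1$. On a real path, $Y$ is comparable to the distance to the saddle, so $|\psi|\le CY^\mu$. Changing $\ln h_j$ by $d$ at fixed $\alpha$ moves the point by $O(dY)$, changes $t$ by $O(d)$, and changes $dt$ by a factor $1+O(d)$. Hence $F_j$ is uniformly $C^\mu$ as a function of $\ln h_j$.

Since $G$ is locally square integrable, $F_j$ vanishes at the zeros of $E_j-1$. Thus $|\zeta|\le C+Cd^{\mu-1}$, where $d$ is now the distance to these zeros in the variable $\ln h_j$. Initially every $\mu<1$ is available, so $\zeta\in L^3_{\rm loc}$. Then $\psi$ is locally Lipschitz, and we can take $\mu=1$. $\square$

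Call a pair of continuous extensions $\tilde\psi_1,\tilde\psi_2$ *admissible* if they satisfy (3.1) and $|\tilde\psi_j(\alpha,\beta)-\psi(\alpha,\beta_1)|\le C|s|$. For such a pair the integrals $I_j^\pm$ are bounded. For small non-real $h$, define bounded functions $a$ and $m$ by
$$F_j=(E_j-1)a+m,\qquad j=1,2.\tag{3.6}$$
This is possible by (3.4).

**Lemma 3.3.** *The functions $a$ and $m$ are continuous across the real axis away from $0$, and $m(h^{(l)})=0$.*

*Proof.* Let $h_j<0$, and use superscripts $\pm$ for limits from $\pm\operatorname{Im}h_j>0$. Then $E_j^\pm=q^{\pm1}E_{j'}$ with $q=\sigma e^{2\lambda\varpi}$.

The arc attached at the left end changes $I^-_{j'}$ into $I^-_{j'}-\ell_\pm$, say. The map $(\alpha,\beta)\mapsto(\pi-\alpha,-\beta)$ preserves $X$ and multiplies $\tilde\psi_j$ by $\sigma_{j'}$. It carries the left arc for one sign to the right arc for the other sign. So the right arc changes $I_{j'}^+$ into $I^+_{j'}+E_{j'}\ell_\mp$. Therefore
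$$a^\pm=\frac{F_j^\pm-F_{j'}}{E_j^\pm-E_{j'}}=I_{j'}^-+\frac{\ell_\mp-q^{\pm1}\ell_\pm}{q^{\pm1}-1}.$$
These two values are equal. Then $m=F_{j'}-(E_{j'}-1)a$ is continuous as well, and $m(h^{(l)})=F_1(h^{(l)})=0$. $\square$

We will use the following estimate. If $f$ is bounded and continuous on $0<|h|<\delta$, has bounded $\bar\partial f$, and vanishes at the points $h^{(l)}$, then
$$|f(h)|\le C\big(\|\bar\partial f\|_\infty+\delta^{-1}\|f\|_\infty\big)|h|.\tag{3.7}$$
To see this, note that $f$ extends continuously with $f(0)=0$. By the Cauchy–Pompeiu formula, $f(h)/h$ equals
$$\frac1\pi\iint\frac{\bar\partial f(h')}{h'(h-h')}\,d^2h'$$
up to a term bounded by a multiple of the bracket in (3.7). On an annulus of bounded modulus, this integral has oscillation $O(\|\bar\partial f\|_\infty)$. Now compare $h$ with a zero $h^{(l)}$ of comparable size.

### 3.3. Construction of the extensions

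Let $\varphi$ be a Lipschitz function that is positive exactly on $I$ and equals $1$ near $0$. For $M$ large and $0<\delta\ll\delta_0\ll1$, define in chart $j$
$$\Gamma_j=\big\{|\operatorname{Im}h|<\delta\varphi(\operatorname{Re}h),\quad(\operatorname{Re}h_j)_-+M|\operatorname{Im}Y|<\delta_0\big\}.$$
We also use the weight
$$\rho(h)=\min\big(|h|,\ \sqrt{1+c_0^2}\,|\operatorname{Im}h|\big),$$
with $c_0>0$ small and fixed. It equals $|h|$ on the sector $\Lambda=\{|\operatorname{Re}h|\le c_0|\operatorname{Im}h|\}$.

Consider two kinds of motion: along a light ray ($\beta_1$ and $\alpha\pm s$ constant) towards $s=0$, and along $\gamma_j(h)$ towards $\alpha=\pi/2$. We claim that both preserve $\Gamma_j$ and do not increase $\rho$.

For the second motion this follows from (3.2). For the first, $\operatorname{Im}Y/s$ and $\operatorname{Im}h_j/(\beta_1s)$ are smooth and positive. So along a ray, $|\operatorname{Im}Y|$ and $|\operatorname{Im}h|$ increase with $|s|$ at rates comparable to $1$ and to $|\beta_1|$ respectively. The first rate handles the second condition in $\Gamma_j$. Where $\operatorname{Re}h_j\ge-|\operatorname{Im}h|$, we have $|\nabla h|\le C|\beta_1|$ by (3.2), so $\operatorname{Re}h$ changes at most $C$ times as fast as $|\operatorname{Im}h|$. This region contains $\Lambda$ and the part of $\Gamma_j$ where $\varphi$ is not constant. The claim follows for small $c_0$ and $\delta$.

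Choose a smooth partition of unity $\chi_1+\chi_2=1$ depending only on $\arg h$, with $\chi_j=1$ on $\{\operatorname{Re}h_j>0\}\setminus\Lambda$. For small $\delta$, the whole path $\gamma_j(h)$ lies in $\Gamma_j$ when $|h|<\delta$, and when $|\operatorname{Im}h|<\delta\varphi(\operatorname{Re}h)$ and $h\in\operatorname{supp}\chi_j$. Given an admissible pair, put
$$\tilde G=\sum_j\frac{\chi_jF_j}{E_j-1},\qquad\tilde\zeta_j=e^{-i\lambda t}\Big(\tilde G+\int_{\pi/2}^\alpha e^{i\lambda t'}\tilde\psi_j\,dt'\Big),\tag{3.8}$$
and extend $\tilde\zeta_j$ by (3.1).

By (3.5), $\tilde\zeta_j$ has trace $\zeta$ at $s=0$, off the separatrix and the resonant streamlines. It has no jump across $\beta_1=0$, because on both sides its value there is obtained by transport from the same real turning point. It may jump across $\alpha\in\pi\mathbb Z$, which does not affect derivatives in $\beta$.

Let $V_j$ be the coefficient that replaces $V$ in chart $j$. Define a new admissible pair by d'Alembert's formula:
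$$\tilde\psi_j^{\rm new}=\frac{\psi(\alpha+s,\beta_1)+\psi(\alpha-s,\beta_1)}2+\frac i2\int_{\alpha-s}^{\alpha+s}\partial_\beta\psi(\alpha',\beta_1)\,d\alpha'+\mathcal W\big[V_j(\tilde\psi_j-i\lambda\tilde\zeta_j)\big].\tag{3.9}$$
Here $\mathcal W$ is half the integral over the backward light triangle. Whenever the right side below is bounded,
$$\partial_{\bar\beta}\tilde\psi_j^{\rm new}=\mathcal W\big[V_j(\partial_{\bar\beta}\tilde\psi_j-i\lambda\partial_{\bar\beta}\tilde\zeta_j)\big].\tag{3.10}$$
Indeed, $\partial_{\bar\beta}$ commutes with $\partial_s^2-\partial_\alpha^2$, and the Cauchy data of the left side vanish by the real Poisson equation. Mollifying in $(\alpha,\beta_1)$ justifies this computation.

**Lemma 3.4.** *For small $\delta_0$, the map (3.9) has an admissible fixed point for which $\partial_{\bar\beta}\tilde\psi_j/s$ and $\bar\partial\tilde G$ are bounded.*

*Proof.* Start from a pseudoanalytic extension in the sense of Dyn'kin [5],
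$$\tilde\psi^0_j=\int\psi(\alpha,\beta_1+s\tau)k(\tau)\,d\tau,\qquad k\in C_c^\infty,\qquad\int\tau^lk\,d\tau=i^l\quad(l=0,1,2).$$
By Lemma 3.2, $\nabla\psi$ belongs to the Zygmund class. Since $(1+i\tau)k$ annihilates affine functions, $|\partial_{\bar\beta}\tilde\psi_j^0|\le C|s|$. The extension is Lipschitz, so, as in Lemma 3.2, $F_j$ and $E_j$ are Lipschitz in $\ln h_j$ on $\operatorname{supp}\chi_j$. Comparing with the real point of the same modulus and using (3.4)–(3.5), we see that $\tilde G$ is bounded.

If two pairs differ by at most $D|s|$, then by (3.3) the corresponding $F_j$ differ by at most $CD\vartheta_j$. Hence $\tilde G$ and $\tilde\zeta_j$ differ by at most $CD$, and the new pairs differ by at most $CDs^2\le C\delta_0D|s|$. The constants do not depend on $\delta_0$ or $\delta$, so the iteration converges.

Suppose now that an iterate satisfies $|\partial_{\bar\beta}\tilde\psi_j|\le D|s|$. Then $|\bar\partial F_j|\le CD\vartheta_j$ by (3.3). By Lemma 3.3, $|\bar\partial m|\le CD$ on the punctured disc, and (3.7) gives $|m|\le C(D+\delta^{-1})|h|$. By (3.6),
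$$\bar\partial\tilde G=\sum_j\frac{\chi_j\bar\partial F_j}{E_j-1}+m\Big(\frac1{E_1-1}-\frac1{E_2-1}\Big)\bar\partial\chi_1.\tag{3.11}$$
Thus $|\bar\partial\tilde G|\le C(D+\delta^{-1})$. By (3.10), the next iterate satisfies the same hypothesis with $C\delta_0(D+\delta^{-1})$ in place of $D$. These bounds are uniform along the iteration and pass to the limit. $\square$

### 3.4. Proof of analyticity

*Proof of Proposition 3.1.* For the fixed point, define
$$B_n=\sup\frac{|\bar\partial\tilde G|}{\rho^n},\qquad M_n=\sup\frac{|m|}{|h|^{n+1}}.$$
Both $B_0$ and $M_0$ are finite. We claim that
$$B_{n+1}+M_{n+1}\le C(B_n+M_n),\tag{3.12}$$
where $C$ may depend on $\delta$ but not on $n$.

Equations (3.8) and (3.10) form a linear integral equation for $e_j=\partial_{\bar\beta}\tilde\psi_j$, with source $\bar\partial\tilde G$. All integrations follow the two motions along which $\rho$ does not increase. So if $|e_j|\le D|s|\rho^n$, the right side of (3.10) is at most $C(D+B_n)s^2|Y|\rho^n$. The homogeneous part is therefore a contraction for every weight $|s|\rho^n$, uniformly in $n$. Summing the Neumann series gives
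$$|e_j|\le CB_ns^2|Y|\rho^n.\tag{3.13}$$
Both estimates in (3.3) now yield
$$|\bar\partial F_j|\le CB_n\rho^n\int_0^\pi\frac{s^2}{|Y|}\,d\alpha\le CB_n\rho^n|h|\vartheta_j^2.$$
In particular $|\bar\partial m|\le CB_n|h|^{n+1}$. Applying (3.7) to $m/h^{n+1}$ gives $M_{n+1}\le C(B_n+M_n)$.

In (3.11), the first term is at most $CB_n\rho^{n+1}$. The second is supported in $\Lambda$, where $\rho=|h|$, so it is at most $CM_{n+1}\rho^{n+1}$. This proves (3.12).

Hence $B_n\le C^{n+1}$. Letting $n\to\infty$ in (3.13) shows that $e_j=0$ where $\rho<1/C$. So near every real point of $\Gamma_j$, the function $\psi$ is holomorphic in $\beta$ on a fixed disc, uniformly in $\alpha$. Its analytic wave front set therefore annihilates $\partial_\beta$.

At the saddle both charts apply, and their fields $\partial_\beta$ are independent. At any other point with $h\in I$, choose $j$ with $h_j\ge0$. Then $X$ and $\partial_\beta$ are independent, and by (2.7) the analytic wave front set also annihilates $X$ [9, Theorem 8.6.1]. In both cases it is empty. Since $I$ was arbitrary, $\psi$ is analytic on $S^*$, and so is $\zeta$ by (2.6). $\square$

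## 4. Analyticity at the elliptic points

### 4.1. Continuation to two Lorentzian cells

Consider the cells
$$\mathcal C=\big\{(x,is):|x|,|s|<\pi,\ |\sin\tfrac s2|<\sqrt\epsilon\cos\tfrac x2\big\},\qquad\mathcal C'=\{(is,y):s,y\in\mathbb R\}.$$
Each is foliated by closed leaves around the saddle and has finite $V$-area. The cell $\mathcal C$ has two corners at the centre. The cell $\mathcal C'$ is the quadrant $z,w>0$, with a corner at each pole.

**Lemma 4.1.** *The solution continues analytically to $\mathcal C$ and $\mathcal C'$. On each closed leaf in these cells,*
$$\max|\zeta|\le|\lambda|^{-1}\max|\psi|.\tag{4.1}$$

*Proof.* Starting from $s=0$, sweep $\mathcal C$ and $\mathcal C'$ respectively with
$$\rho=\frac{|\sin\frac s2|+\delta}{\sqrt\epsilon\cos\frac x2}\quad\text{on }\{\rho<1\},\qquad\rho=|s|+e^{-R}\sqrt{1+y^2}\quad\text{on }\{\rho<R\}.$$
In these ranges both are time functions with compact sublevel sets.

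On a leaf in $\mathcal C$, the first function equals $(p+\delta)/\sqrt{E+p^2}$ with $p=|\sin\frac s2|$. This is increasing in $p$ when $\rho<1$. On a leaf in $\mathcal C'$, the second function has derivative
$$-\frac{\sinh|y|}{\epsilon\sinh|s|}+\frac{e^{-R}|y|}{\sqrt{1+y^2}}$$
with respect to $|y|$, which is negative for $y\ne0$. So on each leaf the only critical points with $s\ne0$ are nondegenerate maxima, and Lemma 2.3 applies. Now let $\delta\to0$ and $R\to\infty$.

On either cell, $X+i\lambda=i(\tilde X+\lambda)$ with $\tilde X$ real. Evaluating at a maximum of $|\zeta|$ on the leaf gives (4.1). $\square$

The compact sublevel sets just used exhaust the cells. They are preserved by motion towards $s=0$ along light rays and along leaves.

### 4.2. Local expansion

Fix an elliptic point and use the coordinates of Lemma 2.1. After complex conjugation, we may assume $\lambda<0$. We say that $\lambda$ is a *threshold* if $\lambda=-2\pi k/T_0$ for an integer $k\ge1$. In that case, let $\psi_k,\zeta_k$ be the $e^{ik\theta}$-components, and set $\nu=\sqrt{k^2+c}$. Since $0<c<8$,
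$$k<\nu<k+2.\tag{4.2}$$
If $\lambda$ is not a threshold, set $\psi_k=\zeta_k=0$.

For small $r$ no other mode is resonant. Hence
$$\zeta-\zeta_k=\int_0^{2\pi}g(r^2,\vartheta)\psi(r,\theta+\vartheta)\,d\vartheta,$$
where $g$ is analytic in $r^2$ with values in $L^2(d\vartheta)$. Also $X\zeta_k=-r^{-2}\psi_k$. The system becomes
$$L\psi=Wr^{-2}\psi_k+\mathcal R\psi,\tag{4.3}$$
where $\mathcal R$ is built from rotation averages and multiplication by analytic radial functions.

For non-integer $\mu$, let $\mathcal P_\mu$ be the class of sums of a polynomial and a function $f$ satisfying $\nabla^lf=O(r^{\mu-l})$ for all $l\ge0$.

**Lemma 4.2.** *If $\lambda$ is not a threshold, then $\psi$ is analytic at the elliptic point. If it is a threshold, fix a non-integer $\mu_*\in(\max(k,\nu-1),\nu)$. Then $\psi$ and $\zeta-\zeta_k$ belong to $\mathcal P_{\mu_*}$, and for some constant $b$,*
$$\zeta_k=b\,r^{\nu-2}e^{ik\theta}+o(r^{\nu-2}).\tag{4.4}$$
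*If $b=0$, then $\psi$ is analytic at the elliptic point.*

*Proof.* We treat the threshold case; the other is the same without the singular term. Consider the property
$$\psi\in\mathcal P_\mu,\qquad r^{-2}\psi_k\in\mathcal P_{\mu-2}.\tag{4.5}$$
Since $\psi\in H^1$, interior estimates on dyadic annuli give (4.5) for $-1<\mu<0$.

Assume (4.5), and let $L_0$ be $L$ with coefficients frozen at the origin. Then $L_0\psi-cr^{-2}\psi_k\in\mathcal P_{\mu-1}$. Let $\Delta_0$ be the standard Laplacian in these coordinates, and let $\Pi_k$ be the projection on mode $k$. Since $\det(a^{ij})=1$, the mean of $1/(a^{ij}\xi_i\xi_j)$ over the unit circle is $1$. The Fourier transform therefore gives
$$\Pi_kL_0^{-1}\Pi_k=\Delta_0^{-1}\Pi_k.\tag{4.6}$$
Now $L_0^{-1}$ maps $\mathcal P_{\mu-1}$ locally into $\mathcal P_{\mu+1}$. After a radial cutoff, (4.6) yields $(\Delta_0-cr^{-2})\psi_k\in\mathcal P_{\mu-1}$.

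This is an Euler equation with exponents $\pm\nu$, and $-\nu$ is excluded since $\psi\in H^1$. Its polynomial source terms have degrees $k+2l$, and they are nonresonant by (4.2). Thus
$$\psi_k\in b'r^\nu e^{ik\theta}+r^2\mathcal P_{\mu-1}.$$
If $\mu+1<\nu$ or $b'=0$, we obtain (4.5) with $\mu+1$. Iterating with $\mu\equiv\mu_*\pmod 1$ gives (4.4). If $b=0$, the iteration continues indefinitely, so $\psi$ and $r^{-2}\psi_k$ are smooth.

To pass from smoothness to analyticity, write the coordinate as $\xi$ and use the identity
$$r^{-2}\psi_k(\xi)=\frac1{2k}\int_0^1(t^{1-k}-t^{1+k})(\Delta_0\psi_k)(t\xi)\,dt.$$
For large $n$ it gives $\|\nabla^n(r^{-2}\psi_k)\|\le Cn^{-2}\|\nabla^{n+2}\psi\|$ in $L^2$ of any small centred disc. Rotations preserve these norms. Put
$$N_n=\sup_{0<d<r_0}d^n\|\nabla^{n+2}\psi\|_{L^2(r<r_0-d)}.$$
As in Morrey–Nirenberg [15], apply the interior estimate to (4.3) on discs whose radii differ by $d/n$. With Leibniz's rule this gives
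$$N_n\le Cn^{-2}N_n+\sum_{l=1}^nC^l\frac{n!}{(n-l)!}N_{n-l}+C^nn!.$$
The first term is absorbed for large $n$, and induction gives $N_n\le C_1^{n+1}n!$. $\square$

### 4.3. Removal of the threshold singularity

**Proposition 4.3.** *The functions $\psi$ and $\zeta$ are real analytic on $S$.*

*Proof.* We must show that $b=0$ in (4.4). We use $\mathcal C$ for the centre and $\mathcal C'$ for the poles.

*Step 1: the corners.* The continuations $u,v$ of $re^{\pm i\theta}$ are real on the cell. Up to a change of sign, a corner is the sector $u,v>0$. We truncate it by two light rays, so that it is small and is preserved by motion towards $s=0$ along rays and leaves.

Let $\zeta_p$ be the polynomial part of $\zeta-\zeta_k$, and set
$$\zeta'=\zeta-\zeta_p,\qquad\psi'=\psi-(X+i\lambda)\zeta_p.$$
On the real disc, $\psi'=O(r^{\mu_*})$ and $\nabla\psi'=O(r^{\mu_*-1})$, while $\zeta'$ has the expansion (4.4). The pair $(\psi',\zeta')$ solves the Poisson equation up to an analytic error of size $O(r^{\mu_*-2})$. It also solves
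$$\big(u\partial_u-v\partial_v-k(1+uv)\big)\zeta'=\frac T{2\pi i}\psi'.$$

Put $\varrho=u+v$ and $\varsigma=(\nu-k)/2-1$. By (4.2), $-1<\varsigma<0$. Let $D$ be the supremum of $|\psi'|/\varrho^{\mu_*}$ over the intersection of the corner with one of the compact sets from Section 4.1. Integrating from $u=v$ and using $\mu_*>k$, we obtain
$$\zeta'=(b+o(1))(uv)^\varsigma u^k+O(D\varrho^{\mu_*}),\tag{4.7}$$
where $o(1)$ refers to $uv\to0$.

The integral of $(uv)^\varsigma u^k$ over a backward light triangle is $O(\varrho^\nu)$. So d'Alembert's formula gives $D\le C+C\varrho_0^2D$, where $\varrho_0$ is the size of the corner. For small $\varrho_0$, this bounds $D$ independently of the compact set. Hence, in the corners, $\psi$ is bounded and $|\zeta|\le C(uv)^\varsigma$ is integrable. Moreover, by (4.7), $\zeta$ is unbounded as $v\to0$ unless $b=0$.

*Step 2: the whole cell.* Take a closed leaf $K=\kappa$ near the boundary of the cell. Let $\Pi$ be the union of the backward light triangles of all points on or inside this leaf. It is compact. Put $M=\max_\Pi|\psi|$. Inside the leaf, $|\zeta|\le M/|\lambda|$ by (4.1).

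In $\mathcal C$ the leaf is spacelike outside the corners, so the rest of $\Pi$ lies in the corners.

In $\mathcal C'$ the function $K=\cosh y+\epsilon\cosh s$ is convex. A point of $\Pi$ outside the leaf therefore satisfies $|\sinh y|\ge\epsilon\sinh|s|$. From such a point the leaf runs causally towards $s=0$, and so stays in $\Pi$. Along it, $|y|-|s|$ starts above a fixed constant and increases at a rate bounded below in the time of $\tilde X$. Hence it enters a corner within bounded time. Transport from that corner gives
$$|\zeta|\le CM+CK^{-2\varsigma},$$
and $VK^{-2\varsigma}$ is integrable on $\mathcal C'$.

In both cells the Cauchy data on $s=0$ contribute a bounded term to d'Alembert's formula. For any fixed compact subset $F$ of the cell, we conclude that
$$M\le C_F+CM\iint_{\text{cell}\setminus F}V .$$
Choosing $F$ large bounds $M$ independently of $\kappa$. By (4.1), $\zeta$ is bounded on the cell, so $b=0$. $\square$

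## 5. Global continuation and absence of eigenvalues

We now write $x=x_1+ix_2$ and $y=y_1+iy_2$.

### 5.1. The Lorentzian strip

**Lemma 5.1.** *The solution continues analytically to $\Sigma=\{(x,is):x\in\mathbb T_{2\pi},\ |s|<\pi,\ K>0\}$.*

*Proof.* It is analytic on $\mathcal C$ and near the centre. Take $\epsilon'<\epsilon$ close to $\epsilon$, and sweep with
$$\rho=\sin^2\tfrac s2-\epsilon'\cos^2\tfrac x2,\qquad0\le\rho\le2(\epsilon-\epsilon').$$
This is a time function away from the centre. On a leaf it equals $(\epsilon-\epsilon')\cos^2\frac x2$ plus a constant. Its minima on leaves thus lie on $x=\pi$, in the known neighborhood of the centre. By Lemma 2.3, the solution extends past $\overline{\mathcal C}$.

For $0<\kappa<1-\epsilon$, the two curves $K=\kappa$ are closed spacelike graphs over $x$, with nonzero imaginary period. So $\zeta=\mathcal G_\kappa\psi$ as in (2.8). In the coordinates $(x,\kappa)$, the light rays solve $dx/d\kappa=c_\pm(x,\kappa)$ with $c_\pm$ real analytic. Along them, $\psi$ and its two null derivatives satisfy Volterra equations.

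On a compact $\kappa$-interval, for $M$ large and $\delta$ small, the complexified rays preserve $\{|\operatorname{Im}x|<\delta e^{M\kappa}\}$ as $\kappa$ increases. Also $\mathcal G_\kappa$ is uniformly bounded on these strips. Picard iteration therefore continues the solution to smaller $\kappa$ as a holomorphic function of $x$. The abstract Cauchy–Kovalevskaya theorem, applied as in Lemma 2.4, makes it analytic in $\kappa$ too. $\square$

### 5.2. The two bidiscs

The region $|x_2|<y_1$ corresponds to $|z|,|w|<1$. Put $K_\pm=\sinh y\pm i\epsilon\sin x$, so that $K_+K_-=\nabla K\cdot\nabla K$. By (2.1),
$$\operatorname{Re}(\bar KK_+)=\frac{|1+\epsilon z|^2-|w|^2|z+\epsilon|^2}{4|zw|}.$$
The numerator equals
$$|1+\epsilon z|^2(1-|w|^2)+(1-\epsilon^2)|w|^2(1-|z|^2),$$
which is at least $(1-\epsilon)^2(1-|zw|^2)$. The same bound holds for $K_-$. Since $|\operatorname{Re}K_\pm|\le2\sinh y_1$, we obtain
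$$\operatorname{Re}\frac{K_\pm}{K-\delta}>0\qquad\text{for }|x_2|<y_1,\quad0\le\delta<\tfrac12(1-\epsilon)^2.\tag{5.1}$$

Let $\tau_\delta=\arg(K-\delta)$, with the branch that vanishes at real points. By (5.1), $\tau_\delta$ increases strictly with $y_2$. This holds both at fixed $x$ and along the null directions on which $x_2$, $y_1$ and $x_1\pm y_2$ are constant.

**Lemma 5.2.** *The solution continues holomorphically to*
$$\mathcal B=\{|x_2|<y_1,\ |\tau_0|<\pi/2\}$$
*and to its reflection in $y$.*

*Proof.* For small $\delta>0$, sweep $\{|x_2|<y_1,\ |\tau_\delta|<\pi/2\}$ with
$$\rho=\tan^2\tau_\delta+\frac{x_2^2}{y_1^2-x_2^2}.$$
Its zero set is the real half-cylinder, onto which the sublevel sets retract at fixed $y_1$. On a sublevel set, points with $y_1\to\infty$ approach the pole $z=w=0$. Points with $y_1\to0$ approach $\Sigma\cap\{K\ge\delta\}$. The solution is known near both, by Proposition 4.3 and Lemma 5.1.

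Suppose $x_2\ne0$. On each null line $d\rho\ne0$: use the direction just described if $\tau_\delta\ne0$, and the orthogonal direction otherwise. On a leaf, $d\rho$ is a nonzero multiple of
$$\operatorname{Re}\big((y_1-x_2)\,d\ln z-(y_1+x_2)\,d\ln w\big),$$
while $K_-\,d\ln z+K_+\,d\ln w=0$. By (5.1), $(y_1-x_2)K_++(y_1+x_2)K_-\ne0$. Hence $d\rho\neq0$ on the leaf, and Lemma 2.3 applies.

Suppose $x_2=0$ and $\rho>0$. The point then lies on the cycle
$$\gamma_{\rm out}(\kappa)=\{x\in\mathbb T_{2\pi},\ \cosh y=\kappa-\epsilon\cos x,\ y_1>0,\ |y_2|<\pi\},$$
with $\operatorname{Re}\kappa>0$ and $\operatorname{Im}\kappa\ne0$. Its period (2.3) is not real, because $\kappa^2$ is not real. Near this cycle, $\rho$ equals a function of $K$ with nonzero differential, plus $O(x_2^2)$. So Lemma 2.4 applies.

Letting $\delta\to0$ gives $\mathcal B$. The reflected domain is treated in the same way. $\square$

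### 5.3. The region between the bidiscs

For imaginary $\kappa$, the period of $\gamma_{\rm out}(\kappa)$ is real and may be resonant. To cross these leaves we also need the trapped cycle.

**Lemma 5.3.** *The solution continues holomorphically to*
$$\mathcal U=\{\tfrac\pi2<x_1<\tfrac{3\pi}2,\ |y_2|<\tfrac\pi2,\ \operatorname{Re}K>0\}.$$

*Proof.* Lemma 5.2 covers the part $|x_2|<|y_1|$, and Lemma 5.1 covers a neighborhood of $x_2=y_1=0$. Sweep the part $|x_2|\ge|y_1|$ with
$$\rho=2|x_2|-\ln\operatorname{Re}K-\ln|\cos x_1|.$$
On this part,
$$\operatorname{Re}K=\cos y_2\cosh y_1-\epsilon|\cos x_1|\cosh x_2\le e^{|x_2|}.$$
Hence $\rho\ge|x_2|$, and the sublevel sets are compact in $\mathcal U$.

Each null line has a direction along which $x_1,y_2$ are fixed, $|x_2|$ increases at unit speed, and $y_1$ changes at unit speed. In this direction the derivative of $\operatorname{Re}K$ is at most $\tanh|x_2|\operatorname{Re}K$. So the derivative of $\rho$ is at least $1$.

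On a leaf, $\rho$ is a function of $x$ alone, with nonzero differential in $x$. The function $x$ is a coordinate on the leaf except where $y=0$. At such a point, with $x_2\ne0$, it has a nondegenerate critical point, so $\rho$ has a saddle. Lemma 2.3 applies in all cases. $\square$

**Lemma 5.4.** *The solution extends across $\gamma_{\rm out}(\kappa)$ for every $\kappa\in i\mathbb R\setminus\{0\}$.*

*Proof.* Here $\operatorname{Re}E=-(1-\epsilon)/2$. On the cycle $\gamma_{\rm in}$ defined by (2.5), we therefore have $\operatorname{Re}\cosh y>0>\operatorname{Re}\cos x$. So nearby points with $\operatorname{Re}K>0$ belong to $\mathcal U$. Also
$$\nabla K\cdot\nabla K=\kappa(\cosh y-\epsilon\cos x)-(1-\epsilon^2)\ne0\quad\text{on }\gamma_{\rm in}.$$
Both factors under the square root in (2.4) have positive real part. The period of $\gamma_{\rm in}$ is thus $\kappa$ times a number with positive real part, and is not real.

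The cycles $\gamma_{\rm in}$ and $\gamma_{\rm out}$ meet at $x=\pi$, and the period of $\gamma_{\rm out}$ is real. Apply Lemma 2.4 to their concatenation. $\square$

### 5.4. Proof of absence of nonzero eigenvalues

*Proof of Theorems 2.2 and 1.1.* Let $x$ be real. The translation $(x,y)\mapsto(x+\pi,y+i\pi)$ fixes $z$ and $w$, preserves (2.6), and increases $\tau_0$ by $\pi$. By Lemmas 5.2 and 5.4, the solution is defined near the fundamental domain $\{y_1>0,\ |\tau_0|\le\pi/2\}$. For large $y_1$ it is invariant under the translation, being a power series in $z,w$. It therefore extends invariantly to all of $y_1>0$, and likewise to $y_1<0$.

The two extensions join across $\Sigma$ and its translates. Thus $\psi$ and $\zeta$ are holomorphic and $2\pi i$-periodic in $y$ away from the zeros of $K$. They have limits independent of $x$ as $y_1\to\pm\infty$.

*The singularities are poles.* Near either component of $\{K=0\}$ use the coordinates $(x,\kappa)$. The transport equation becomes
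$$\partial_x\zeta=\frac{\kappa f}{\sinh y},\qquad f:=\psi-i\lambda\zeta=-V^{-1}\Delta\psi.\tag{5.2}$$
At $\kappa=0$ we have $\sinh y=\pm i\sqrt{1-\epsilon^2\cos^2x}$. So the period is comparable to $|\kappa|$ in modulus, and (2.8) gives $\max_x|\zeta|\le C\max_x|\psi|$ for small $\kappa\ne0$.

Along the light rays with $y_1$ and $x\pm y_2$ constant, parametrized by $y_2$,
$$|\operatorname{Re}\dot\kappa|\ge C^{-1},\qquad|\operatorname{Im}\dot\kappa|\le C|\operatorname{Im}\kappa|.$$
In one direction along each ray, $d=|\operatorname{Re}\kappa|+|\operatorname{Im}\kappa|$ therefore increases at a rate bounded below. Let $M_0(r)$ and $M_1(r)$ be the maxima of $|\psi|$ and $|\nabla\psi|$ on $\{r\le d\le r_0\}$. Integrating the wave equation along the rays gives
$$M_1(r)\le C+C\int_r^{r_0}\frac{M_0(t)}{t^2}\,dt,\qquad M_0(r)\le C+C\int_r^{r_0}M_1(t)\,dt.$$
Call the right sides $U_1$ and $U_0$. Then $U=U_0+rU_1$ satisfies $-U'\le CU/r$. So $\psi$ grows at most polynomially, and $\psi,\zeta$ are meromorphic in $\kappa$.

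*The function $\zeta$ has no pole.* Suppose $\psi=p(x)\kappa^{-n}+O(\kappa^{1-n})$ with $n\ge1$ and $p\not\equiv0$. On $K=0$ we have $\nabla K\cdot\nabla K=-(1-\epsilon^2)$. The coefficients of $\kappa^{-n}$ in $f$ and in $i\lambda\zeta$ are therefore
$$\frac{n(n+1)}2\,p\qquad\text{and}\qquad\Big(1-\frac{n(n+1)}2\Big)p.$$
If $n\ge2$, the terms of order $\kappa^{-n}$ in (5.2) show that $p$ is constant. Integrating the terms of order $\kappa^{1-n}$ over $x$ then gives $p=0$, a contradiction. If $n=1$, the second coefficient vanishes. If $\psi$ has no pole, neither does $\zeta$.

So for every real $x$, the function $\zeta(x,\cdot)$ is entire and bounded. By Liouville's theorem it equals its limit at $y_1=+\infty$, which does not depend on $x$. This proves Theorem 2.2. For an eigenfunction it gives $\omega=VX\zeta=0$, which proves Theorem 1.1. $\square$

## 6. Inviscid damping and scattering

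Let $P$ be the orthogonal projection of $L^2(S)$ onto $\ker X$, which is averaging over streamlines. Stream functions are taken with mean zero, and $H^{-1}$ carries the norm dual to $\|\nabla\psi\|$. For $\operatorname{Re}p>0$, set
$$b_p(\psi,\varphi)=\langle X(X+p)^{-1}\psi,\varphi\rangle,\qquad\mathcal A(p)=N-X(X+p)^{-1}.$$
Also set $b_0(\psi,\varphi)=\langle(1-P)\psi,\varphi\rangle$ and
$$s_p(\psi,\varphi)=(b_0-b_p)(\psi,\varphi)=p\langle(X+p)^{-1}(1-P)\psi,\varphi\rangle.$$

### 6.1. The transport resolvent

On each family of streamlines, use the period $T$ and the angle $\theta$ measured from $x=\pi$. Then $V\,dxdy=w(T)\,dT\,d\theta/2\pi$ for a positive weight $w$. If $\psi_k(T)$ now denote the Fourier coefficients in $\theta$, then
$$s_p(\psi,\varphi)=\sum_{\text{families}}\ \sum_{k\ne0}\int_{T_0}^\infty\frac{Tw\,\psi_k\bar\varphi_k}{T-T_k}\,dT,\qquad T_k=-\frac{2\pi ik}p.\tag{6.1}$$

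**Lemma 6.1.** *Put $\varrho=\ln(T-T_0)$. For every $M$,*
$$\sum_{k\neq0}|k|^{1/4}\big\|T^Mw^{1/2}\psi_k\big\|^2_{H^{3/4}(\mathbb R_\varrho)}\le C_M\|\nabla\psi\|^2.\tag{6.2}$$
*As forms on $H^1$, we have $\|s_p\|\le C\min(1,|p|)$, and $\|b_p\|\to0$ as $|p|\to\infty$. Moreover,*
$$\int_{\mathbb R}\|e^{-tX}(1-P)f\|_{H^{-1}}^2\,dt\le C\|f\|^2.\tag{6.3}$$

*Proof.* Near an elliptic point, $\varrho=2\ln r+\mathrm{const}$. There the Dirichlet integral controls $\sum_{k\neq0}(\|\psi_k\|^2_{H^1(d\varrho)}+k^2\|\psi_k\|^2_{L^2(d\varrho)})$.

Near the separatrix, Section 3.1 shows that $T\asymp|\ln|h||$ and $|w'|\le Cw$. It also shows that $\partial_T$ at fixed $\theta$ is a combination of $h\partial_h|_\alpha$ and $X$ with bounded coefficients. So $\partial_T$ and $T^{-1}\partial_\theta$ are bounded vector fields. Sobolev's inequality gives $\|T^{M'}\psi\|\le C\|\nabla\psi\|$ for every $M'$.

On each unit $\varrho$-interval, use
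$$|k|^{1/4}\|g\|_{H^{3/4}}^2\le C\|g\|_{H^1}^{3/2}\|kg\|_{L^2}^{1/4}\|g\|_{L^2}^{1/4},$$
and put all powers of $T$ on the last factor. Summing with Hölder's inequality gives (6.2).

In the variable $\varrho$, the kernel in (6.1) is $e^\varrho/(e^\varrho-(T_k-T_0))$. It is bounded outside a unit interval, and is a Cauchy kernel inside it. Hence, uniformly in $T_k$,
$$\Big|\int\frac{\Phi\,dT}{T-T_k}\Big|\le C\|\Phi\|_{L^1\cap C^{1/8}(\mathbb R_\varrho)}.\tag{6.4}$$
With (6.2), this gives $\|s_p\|\le C$. The identity $T_k/(T-T_k)=T/(T-T_k)-1$ and the bound $|T_k|\ge2\pi/|p|$ give $\|s_p\|\le C|p|$.

The modes $|k|>k_0$ contribute $O(k_0^{-1/4})$ to $b_p$. On each fixed mode, the multiplier $T_k/(T_k-T)$ of $b_p$ tends to zero as $|p|\to\infty$. So $\|b_p\|\to0$.

Finally, $|\langle(X+p)^{-1}(1-P)\psi,\psi\rangle|\le C\|\nabla\psi\|^2$ uniformly for $\operatorname{Re}p>0$. By Kato's smoothness criterion [11], this uniform resolvent bound implies (6.3). $\square$

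### 6.2. A uniform resolvent estimate

**Lemma 6.2.** *Fix $k\ne0$. Let $g_n=g_n(r)e^{ik\theta}$ be bounded in $\dot H^1(\mathbb R^2)$, let $z_n\in\mathbb C\setminus[0,\infty)$, and put*
$$B_n=\int_{\mathbb R^2}\frac{|g_n|^2}{r^2-z_n}.$$
*If $\operatorname{Im}B_n\to0$, then $\operatorname{Re}B_n\ge-\frac18\|\nabla g_n\|^2-o(1)$.*

*Proof.* By scaling we may assume $|z_n|=1$. Along a subsequence, $z_n\to z_*$ and $g_n\rightharpoonup g$. The region near $r=0$ contributes a negligible amount to $B_n$. The region near $r=\infty$ contributes an asymptotically real and nonnegative amount.

If $z_*\notin\mathbb R$, the hypothesis forces $g=0$. If $z_*=-1$, the limiting integrand is nonnegative. If $z_*=1$, the Plemelj formula forces $g(1)=0$. In that case
$$\int_{r<1}\frac{|g|^2}{1-r^2}\le\frac18\int_{r<1}|\nabla g|^2,$$
because the positive function $\phi=r(1-r^2)$ solves $-\phi''-\phi'/r+\phi/r^2=8\phi/(1-r^2)$. $\square$

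**Proposition 6.3.** *For every $p_0>0$ there is $C$ such that*
$$\|\nabla\psi\|\le C\|\mathcal A(p)\psi\|_{H^{-1}}\qquad\text{for }\operatorname{Re}p>0,\ |p|\ge p_0.$$

*Proof.* Suppose instead that $\|\nabla\psi_n\|=1$ and $\mathcal A(p_n)\psi_n\to0$. By Lemma 6.1 the sequence $p_n$ is bounded, so we may assume $p_n\to p$ and $\psi_n\rightharpoonup\psi$. If $\operatorname{Re}p>0$, compactness of $b_p$ gives $\psi\ne0$. Then $N\psi$ is an unstable eigenfunction of (2.2), which is impossible. So $p=i\lambda$ with $\lambda\ne0$.

*The weak limit vanishes.* Taking the real part of $\langle\mathcal A(p_n)\psi_n,\psi_n\rangle/p_n$ gives
$$\operatorname{Re}\langle(X+p_n)^{-1}(1-P)\psi_n,\psi_n\rangle\to0.$$
Every mode contributes a nonnegative Poisson integral to this quantity. Hence $\psi_k(T_k)=0$ whenever the limiting value $T_k=-2\pi k/\lambda$ exceeds $T_0$.

By (6.2) and (6.4), $(X+p_n)^{-1}\psi_n$ converges in distributions on $S^*$ to the function $\zeta$ with
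$$\zeta_k=\frac{T\psi_k}{i\lambda(T-T_k)}\quad(k\ne0),\qquad P\zeta=\frac{P\psi}{i\lambda}.$$
The pair $(\psi,\zeta)$ solves (2.6) on $S^*$.

We check that $\zeta\in L^2_{\rm loc}(S^*)$. Hardy's inequality in $T$, summed over $k$, bounds the local $L^2$ norm of $\zeta/T$ by $\|\nabla\psi\|$. So $\zeta\in L^{3/2}_{\rm loc}$, and elliptic regularity gives $\nabla\psi\in L^6_{\rm loc}$. Then $T\nabla\psi\in L^2_{\rm loc}$, and Hardy's inequality now gives $\zeta\in L^2_{\rm loc}(S^*)$. By Theorem 2.2, $\psi=0$.

*The sequence cannot concentrate.* Since $\psi_n\rightharpoonup0$, we have $b_0(\psi_n,\psi_n)\to0$. By (6.2) and (6.4), large $|k|$ and large $T$ contribute uniformly little to (6.1). Compact ranges of $k$ and $\varrho$ contribute $o(1)$. All that remains is the threshold mode near each elliptic point at which $\lambda$ is a threshold. By Lemma 2.1,
$$o(1)=\langle\mathcal A(p_n)\psi_n,\psi_n\rangle=1+\sum c\,B_n+o(1).\tag{6.5}$$
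The sum runs over these points. Each $B_n$ is as in Lemma 6.2, with $z_n=T_k/T_0-1$ and $g_n=\Pi_k(\chi\psi_n)$. Here $\chi$ is supported in a small disc and equals $(TW/cT_0)^{1/2}$ times a radial cutoff.

The numbers $\operatorname{Im}B_n$ all have the same sign, so each tends to zero. By (4.6), $\|\nabla\Pi_kg\|^2\le\int a^{ij}(0)\partial_ig\,\partial_j\bar g$ for every $g$. Given $\delta>0$, sufficiently small discs therefore give $\sum\|\nabla g_n\|^2\le1+\delta+o(1)$. By Lemma 6.2, the real part of the right side of (6.5) is at least
$$1-(1+\delta)\frac{\max c}8-o(1).$$
For small $\delta$ this is positive, since $c<8$. This is a contradiction. $\square$

### 6.3. Proof of inviscid damping

*Proof of Theorem 1.2.* Let $\eta=Xy=-\partial_x\psi_\epsilon$, so that $V\eta=-\partial_x\omega_\epsilon$. Choose a smooth $\chi$ that vanishes for $K\le3$ and equals $1$ for large $K$, and put
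$$y^\circ=y-\operatorname{sgn}(y)\chi(K)\ln K.$$
By (2.1), $y^\circ$ is smooth on $S$, and $Xy^\circ=\eta$.

*Step 1: decomposition.* Let
$$\mathcal H_c=\{f\in L^2(S):Pf=0,\ \langle f,y^\circ\rangle=0\}.$$
This space is invariant under (2.2), since $\langle Af,\eta\rangle=0$. It contains $\eta$. A continuous function with $Pf=0$ vanishes at the elliptic points, and this shows that $\mathcal H_c\cap\mathcal H_1=\mathbb C\eta$. Hence the energy is coercive on the orthogonal complement of $\eta$ in $\mathcal H_c$.

Projecting with respect to the energy, write the initial datum as $f_\infty+f_0$, with $f_0\in\mathcal H_c$ and $Af_\infty\perp\mathcal H_c$. Both parts are bounded by the datum. Then $Af_\infty\in\ker X+\mathbb Cy^\circ$, so $XAf_\infty=c_\infty\eta$ for some $c_\infty$. The solution with datum $f_\infty$ is $f_\infty-c_\infty t\eta$. We set $\omega_\infty=Vf_\infty$.

Write the solution with datum $f_0$ as $f=f_d+\alpha(t)\eta$ with $f_d\perp\eta$, and let $\psi_d=N^{-1}f_d$. Set $\omega_d=Vf_d$ and $a=c_\infty t-\alpha$. Conservation of energy gives $\|f_d(t)\|\le C\|f_0\|$. Also $\|\eta\|^2\dot\alpha=\langle Af_d,X\eta\rangle$, so
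$$|\dot\alpha|\le C\|\nabla\psi_d\|.\tag{6.6}$$

*Step 2: the space-time estimate.* The Laplace transform of $\psi=\psi_d+\alpha\eta$ satisfies
$$\mathcal A(p)\hat\psi=F:=(X+p)^{-1}f_0.$$
We claim that
$$\|\nabla\hat\psi_d\|\le C\|F\|_{H^{-1}}\qquad\text{for all }\operatorname{Re}p>0.\tag{6.7}$$
By Proposition 6.3, it suffices to consider small $p$. Put $\beta=p\hat\alpha$. Since $\mathcal A(p)\eta=pX(X+p)^{-1}y^\circ$, the equation reads
$$N\hat\psi_d-X(X+p)^{-1}(\hat\psi_d-\beta y^\circ)=F.$$
Pair it with $\hat\psi_d+\beta y^\circ$. Using $N\hat\psi_d\in\mathcal H_c$, we get
$$\|\nabla\hat\psi_d\|^2-b_p(\hat\psi_d-\beta y^\circ,\hat\psi_d+\beta y^\circ)=\langle F,\hat\psi_d+\beta y^\circ\rangle.$$
With $b_0$ in place of $b_p$, the real part of the left side is
$$\langle(N-1)\hat\psi_d,\hat\psi_d\rangle+\|P\hat\psi_d\|^2+|\beta|^2\|(1-P)y^\circ\|^2.$$
This controls $\|\nabla\hat\psi_d\|^2+|\beta|^2$, because $\mathcal H_1\cap\ker P=\mathbb C\eta$. Since $\|b_p-b_0\|\le C|p|$, (6.7) follows.

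Now apply Plancherel's theorem on vertical lines and let $\operatorname{Re}p\to0$. Together with (6.3), this gives
$$\int_0^\infty\|\nabla\psi_d\|^2dt\le C\int_0^\infty\|e^{-tX}f_0\|^2_{H^{-1}}dt\le C\|f_0\|^2.$$
With (6.6), this proves (1.2). The derivative $\partial_tf_d$ is bounded in $H^{-1}$, so $\|\nabla\psi_d(t)\|$ is uniformly continuous. Hence it tends to zero, and so does $\dot\alpha$.

*Step 3: scattering.* By the uniform bound on $f_d$, it suffices to treat the dense set of data $f_0\in\mathcal H_c$ with $Xf_0\in L^2$. For these, $\partial_tf$ is also a solution in $\mathcal H_c$. Step 2 applied to $\partial_tf$, together with (6.6), gives $\nabla\partial_t\psi\in L^2_tL^2$.

The function $g=Af=f_d-\psi_d$ solves $(\partial_t+X)g=-\partial_t\psi$. By the dual of (6.3), $e^{tX}(1-P)g(t)$ converges in $L^2(S)$. Finally, $f_d=(1-P)(g+\psi_d)$ and $\psi_d\to0$. So $e^{tX}f_d(t)$ converges, which completes the proof of (1.3). $\square$

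*Proof of Corollary 1.3.* In the quotient space, the class of $f_\infty$ belongs to the kernel of the generator. For $f_0\in\mathcal H_c$ and smooth $g$, estimate (1.2) shows that $\langle Af(t),g\rangle$ is square integrable for $t>0$. The reflection $x\mapsto-x$ reverses time and preserves $\mathcal H_c$, so the same holds for $t<0$. The corresponding spectral measures therefore have $L^2$ densities. Since smooth $g$ are dense, the class of $f_0$ lies in the absolutely continuous subspace. $\square$
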